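\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\D}{\mathfrak{D}}
\newcommand{\zm}{\zeta^{\mathfrak m}}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\dep}{dep}

\title{A two-sided regularization theorem and a basis of the relations among motivic multiple zeta values}
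\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\vspace{-30pt}
\begin{abstract}
We give an explicit basis of the space of all linear relations among motivic multiple zeta values.
It has one member for each admissible index which is not made of 2's and 3's.
For an index containing 1, this member is the drop~1 relation of Hirose, Maesaka, Seki and Watanabe;
their family extends the linear part of Kawashima's relation.
For the remaining indices it is a new relation of the same shape.
Both kinds come from a regularization theorem for nested sums with poles at the two ends of the
range of summation, which we prove at the motivic level.
That they leave no relation out follows from an identity between two quadratic polynomials modulo~2.
\end{abstract}

\section{Introduction}

By a \emph{two-sided index} we mean a sequence $\bk=(k_1,\ldots,k_r)$ with entries in
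$\{1,2,\ldots\}\cup\{\bar1,\bar2,\ldots\}$. We write $|k_i|$ for the entry without its bar, and
$\wt(\bk)=\sum|k_i|$ for the weight. For a positive integer $N$, put
\begin{equation}\label{twosided}
\zeta_N(\bk)\coloneqq\sum_{n_1,\ldots,n_r}\ \prod_{k_i\text{ unbarred}}\frac1{n_i^{k_i}}
\prod_{k_i\text{ barred}}\frac1{(N-n_i)^{|k_i|}},
\end{equation}
where $0<n_i<N$, and where $n_i<n_{i+1}$ if $k_i$ is unbarred and $n_i\le n_{i+1}$ if $k_i$ is barred.
We call $\bk$ \emph{admissible} if its last entry is unbarred and at least 2.
An \emph{index} is a two-sided index without bars. For an index, \eqref{twosided} is the usual multiple harmonic sum,
and it tends to the multiple zeta value $\zeta(\bk)$ in the admissible case.

In \S\ref{sec:reg} we show that every sum \eqref{twosided} is an integral linear combination of multiple harmonic sums,
with coefficients independent of $N$. If $\bk$ is admissible and has a bar, the sum tends to $0$,
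and a relation among multiple zeta values results. For example,
\[\zeta_N(\bar2,2)=\zeta_N(4)-4\zeta_N(1,3)\]
gives $\zeta(4)=4\zeta(1,3)$. We prove that all these relations hold for motivic multiple zeta values
(Theorem~\ref{regthm}).

In \S\ref{sec:basis} we select two families among them.
\begin{enumerate}
\item[(I)] Take an admissible index containing 1, and replace every $1$ by $1+\bar1$. The limit of $\zeta_N$ does not change.
\item[(II)] Take an admissible index made of 1's and 2's which contains two adjacent 1's.
Replace the first such pair by $\bar2$, and every other $1$ by $1+\bar1$. The limit of $\zeta_N$ is $0$.
\end{enumerate}
Our main result (Theorem~\ref{main}) is that \emph{the relations {\rm(I)} and {\rm(II)} form a basis of the space of all
linear relations among motivic multiple zeta values}, over $\Q$ and even over $\Z_{(2)}$.

Kawashima's relation \cite{Kaw,KXY} and the regularized double shuffle relation \cite{IKZ} are each expected to
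exhaust the relations among multiple zeta values. We do not settle these conjectures; see \S\ref{sec:remarks}.
Completeness at the motivic level was recently established for the associator relations by OpenAI \cite{OAI}
(see also \cite{W,ES}). Hirose \cite{Hi} proved that the confluence relations of \cite{HS} reduce every multiple zeta value
to Brown's basis \cite{Br2} over $\Z_{(2)}$. These two systems are highly redundant.
The family (I) is the drop~1 relation of Hirose, Maesaka, Seki and Watanabe \cite{HMSW}, who proved it for real
multiple zeta values and showed that it contains the linear part of Kawashima's relation.
Our theorem shows that their relation is motivic, that it makes up all but an exponentially small proportion of a basis,
and that (II) is exactly what has to be added.

The idea of working modulo~2 is taken from \cite{OAI,Hi}, although we use none of the results of these papers.
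Nested sums with factors $1/(N-n)$ come from \cite{MSW,HMSW}. The exchange of two factors in Lemma~\ref{factor}
is a familiar device in the theory of linear difference equations, see for instance \cite{Bo}.

\section{Regularization of two-sided sums}\label{sec:reg}

Let $\RR$ be the free $\Z$-module on the set of indices, and $\RR^0_k$ the submodule spanned by the admissible indices of weight $k$.
All symbols depending on a (two-sided) index are extended by linearity. For an index $\bl=(l_1,\ldots,l_r)$ let
$\Li_\bl(s)=\sum_{0<n_1<\cdots<n_r}s^{n_r}n_1^{-l_1}\cdots n_r^{-l_r}$, so that
\begin{equation}\label{genfun}
\sum_{N=1}^\infty\zeta_N(\bl)s^N=\frac{s}{1-s}\Li_\bl(s).
\end{equation}
As $s\to1$, the function $\Li_\bl(s)$ behaves like a polynomial in $\log(1-s)$ with constant term $\zeta(\reg\bl)$,
where $\reg$ is the shuffle regularization. The map $\reg$ fixes admissible indices.
By \cite[Prop.~8]{IKZ} it has integer coefficients, that is, it sends indices of weight $k\ge1$ into $\RR_k^0$.
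We denote by $\HH$ the $\Q$-algebra of motivic multiple zeta values $\zm(\bl)$ as in \cite{Br2}.

\begin{prop}\label{expand}
For each two-sided index $\bk$ there is a unique element $\D(\bk)\in\RR$ such that
\[\zeta_N(\bk)=\zeta_N\bigl(\D(\bk)\bigr)\quad\text{for all } N\ge1.\]
It is homogeneous of weight $\wt(\bk)$.
\end{prop}

\begin{thm}\label{regthm}
If $\bk$ is admissible and has at least one bar, then
\[\zm\bigl(\reg\D(\bk)\bigr)=0.\]
\end{thm}

For the real numbers $\zeta(\bl)$ the theorem is easy. Fix $n=n_r$ in \eqref{twosided}. The sum over one barred variable is at most
$n/(N-n)$, and the sum over each other variable is at most $1+\log N$. Hence
\begin{equation}\label{estimate}
0\le\zeta_N(\bk)\le(1+\log N)^{r-2}\sum_{n=1}^{N-1}\frac1{n(N-n)}\le\frac{2(1+\log N)^{r-1}}N,
\end{equation}
and $\Li_{\D(\bk)}(s)\to0$ as $s\to1$ by Abel's theorem.

We begin with the proposition, whose proof also gives a way to compute $\D$.
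Let $\Lambda$ be $\Z$ or $\F_2$, let $u,v$ be commuting indeterminates, and put $M=u+v$.
We consider formal series in non-commuting letters of positive weights.
A series $1+\sum_w c_w w$, where $w$ runs over the non-empty words, is said to be \emph{of type $u$} if each $c_w$ lies in
$u^{-1}\Lambda[u^{-1},M^{-1}]$ and is homogeneous of degree $-\wt(w)$. Series \emph{of type $v$} are defined in the same way.

\begin{lem}\label{factor}
If $A$ is of type $u$ and $B$ is of type $v$, there are unique series $A'$ of type $u$ and $B'$ of type $v$ such that $AB=B'A'$.
They satisfy $A'\equiv A$ and $B'\equiv B$ modulo $M^{-1}$.
\end{lem}

\begin{proof}
Because of $u^{-1}v^{-1}=M^{-1}(u^{-1}+v^{-1})$, the ideal $(u^{-1},v^{-1})$ of $\Lambda[u^{-1},v^{-1},M^{-1}]$ is equal to
\[u^{-1}\Lambda[u^{-1},M^{-1}]\oplus v^{-1}\Lambda[v^{-1},M^{-1}].\]
The sum is direct by the uniqueness of partial fractions in $u$ for fixed $M$.
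If subscripts denote the components of a given weight, the equation to be solved is
\[A'_j+B'_j=(AB)_j-\sum_{0<i<j}B'_iA'_{j-i}\qquad(j\ge1),\]
and it determines $A'_j$ and $B'_j$ inductively. The congruences hold since $u^{-1}v^{-1}$ is divisible by $M^{-1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{expand}]
Uniqueness follows from \eqref{genfun} and the linear independence of the functions $\Li_\bl(s)$.

Let $\WW$ be the ring of formal series over $\Z$ in letters $a_j,b_j$ of weight $j$ $(j\ge1)$.
To a two-sided index $\bk$ we attach the word $w_\bk$ by $j\mapsto a_j$ and $\bar j\mapsto b_j$. With
\[A(u)=1+\sum_{j\ge1}a_ju^{-j},\qquad B(v)=\Bigl(1-\sum_{j\ge1}b_jv^{-j}\Bigr)^{-1},\]
the definition \eqref{twosided} reads
\[G_N\coloneqq\sum_\bk\zeta_N(\bk)w_\bk=B(N-1)A(1)\cdot B(N-2)A(2)\cdots B(1)A(N-1).\]
By Lemma~\ref{factor} there is a substitution $\sigma_M$ of the letters $a_j,b_j$, with coefficients in $\Z[M^{-1}]$, such that
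\begin{equation}\label{exchange}
A(u)B(v)=\sigma_M\bigl(B(v)A(u)\bigr)\qquad(u+v=M);
\end{equation}
it is defined by $\sigma_M(A)=A'$ and $\sigma_M(B)=B'$. Taking for $M$ a positive integer and regrouping the factors, we find
\[G_{M+1}=B(M)\cdot A(1)B(M-1)\cdots A(M-1)B(1)\cdot A(M)=B(M)\,\sigma_M(G_M)\,A(M).\]
By homogeneity and the congruences in Lemma~\ref{factor}, we can write
\begin{equation}\label{rho}
B(M)\,\sigma_M(X)\,A(M)=X+\sum_{j\ge1}M^{-j}\rho_j(X)\qquad(X\in\WW)
\end{equation}
with $\Z$-linear maps $\rho_j$ which do not depend on $M$ and raise the weight by $j$.
Put $\rho_\bl=\rho_{l_r}\circ\cdots\circ\rho_{l_1}$ for an index $\bl=(l_1,\ldots,l_r)$.
Since $G_1=1$, we obtain $G_N=\sum_\bl\zeta_N(\bl)\rho_\bl(1)$. Thus the elements $\D(\bk)$ defined by
\begin{equation}\label{Dformula}
\sum_\bk\D(\bk)\otimes w_\bk=\sum_\bl\bl\otimes\rho_\bl(1)
\end{equation}
have the required properties.
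\end{proof}

Later we shall compute $\D$ in the following way.

\begin{lem}\label{special}
Let $\pi$ be a weight-preserving continuous ring homomorphism from $\WW$ to a ring $\WW'$ of formal series over $\Lambda$,
and write again $A,B$ for $\pi(A),\pi(B)$. Suppose that $\sigma'_M$ is a substitution of the letters of $\WW'$,
with coefficients in $\Lambda[M^{-1}]$, which satisfies \eqref{exchange} and for which $\sigma'_M(A)$ and $\sigma'_M(B)$
are of types $u$ and $v$. Define $\rho'_j$ from $\sigma'_M$ as in \eqref{rho}. Then
\[\sum_\bk\D(\bk)\otimes\pi(w_\bk)=\sum_\bl\bl\otimes\rho'_\bl(1).\]
\end{lem}

\begin{proof}
The uniqueness in Lemma~\ref{factor} gives $\pi\sigma_M=\sigma'_M\pi$, hence $\pi\rho_j=\rho'_j\pi$.
Apply $\pi$ to \eqref{Dformula}.
\end{proof}

We turn to Theorem~\ref{regthm}. We shall replace the estimate \eqref{estimate} by an argument about poles of a function of two variables,
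and first recall the standard facts which are needed.

Let $\mathcal M_{0,5}$ be the complement of the lines $s=0,1$, $t=0,1$ and $s=t$ in the $(s,t)$-plane, and $\OO$ its coordinate ring over $\Q$.
Let $\Omega^1$ be the $\Q$-span of the logarithmic differentials of $s,\,t,\,1-s,\,1-t,\,t-s$.
Let $\PP$ be the $\Q$-space of homotopy invariant iterated integrals of forms in $\Omega^1$, taken from the tangential base point $s/t=t=0$
and regarded as functions on the triangle $0<s<t<1$. It is spanned by the coefficients of the solution $K$ of the universal
Knizhnik--Zamolodchikov (KZ) equation which is normalized at this point, and its elements have expansions in $\Q[[s/t,t]][\log(s/t),\log t]$.
It contains $\PP_1(s)$ and $\PP_1(t)$, where $\PP_1(p)$ is the $\Q$-span of the functions $(\log p)^j\Li_\bl(p)$.
We use the following.
\begin{enumerate}
\item[(a)] $\OO\otimes\PP$ embeds into the ring of functions on the triangle.
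\item[(b)] For $h\in\PP$, we have $h/(s-\alpha)\in\partial_s\PP$ if $\alpha\in\{0,1,t\}$, and $h/(t-\alpha)\in\partial_t\PP$ if $\alpha\in\{0,1,s\}$.
\item[(c)] The motivic Drinfeld associator $\Phi^{\mathfrak m}$, obtained from the KZ associator $\Phi$ by writing $\zm$ for $\zeta$,
satisfies the pentagon equation.
\end{enumerate}
For (a) and (b) see \cite{Br1}. The statement (c) is the motivic form of Drinfeld's equation \cite{Dr}, and expresses that the fundamental
groupoid of $\mathcal M_{0,5}$ is motivic \cite{DG}.

After blowing up $(0,0)$ and $(1,1)$ the triangle becomes a pentagon. Near each side we use coordinates $(p,q)$ in which the side is
$q=0$, $0\le p\le1$:
\[\renewcommand{\arraystretch}{1.5}
\begin{array}{c|ccccc}
 &S_1&S_2&S_3&S_4&S_5\\
 &s=0&t=1&s=t=1&s=t=0&s=t\\\hline
p&t&s&\frac{1-t}{1-s}&\frac st&s\\
q&\frac st&\frac{1-t}{1-s}&1-s&t&\frac{t-s}{t(1-s)}
\end{array}\]
With $p$ increasing, $S_1S_2S_3$ and $S_4S_5$ are two paths from the base point to the vertex $S_3\cap S_5$.
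At each vertex the local coordinates coming from the two sides agree up to units with constant term $1$.

Put $\VV=\HH\otimes\Q[p,p^{-1},(1-p)^{-1}]\otimes\PP_1(p)$. An element of $\VV$ has an expansion at $p=0$ in $\HH((p))[\log p]$,
which determines it. It also has an expansion at $p=1$ in $\HH((1-p))[\log(1-p)]$, defined by using $\Phi^{\mathfrak m}$ instead of $\Phi$
in the connection formula. The constant term of $\Li_\bl(p)$ at $p=1$ is then $\zm(\reg\bl)$.

\begin{lem}\label{sides}
There are $\OO$-linear maps $\varepsilon_i\colon\OO\otimes\PP\to\VV((q))[\log q]$ $(1\le i\le5)$, commuting with partial derivatives,
with the following properties.

1) $\varepsilon_1$ and $\varepsilon_4$ are the ordinary expansions along $S_1$ and $S_4$.

2) If $S_i$ and $S_j$ meet, then $\varepsilon_i(h)$ and $\varepsilon_j(h)$ have the same expansion at the common vertex.

3) If $h\in\PP$, then $\varepsilon_i(h)$ contains no negative power of $q$.
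\end{lem}

\begin{proof}
For a vertex $c$, let $K_c$ be the solution of the KZ equation normalized at $c$. Let $S_i$ lead from $c$ to $c'$.
Along $S_i$ we have $K_c=H(p,q)L(p)q^{\,\xi}$. Here $\xi$ is the residue along $S_i$, $L(p)$ is the normalized solution of the
one-variable KZ equation on $S_i$, and $H=1+O(q)$ is a power series in $q$ with coefficients over $\Q[p,p^{-1},(1-p)^{-1}]$.
The expansion of this series at $p=1$, in the above sense, is a formal solution at $c'$.
Its terms of order $q^0$ show that it is $K_{c'}\Phi_i^{\mathfrak m}$, where $\Phi_i^{\mathfrak m}$ is $\Phi^{\mathfrak m}$ evaluated at the two residues on $S_i$.

Define $\varepsilon_i(K)$ to be the expansion of $K_c$ along $S_i$, multiplied on the right by
$1$, $\Phi^{\mathfrak m}_1$, $\Phi^{\mathfrak m}_2\Phi^{\mathfrak m}_1$, $1$, $\Phi^{\mathfrak m}_4$ for $i=1,\ldots,5$ respectively.
Taking coefficients defines $\varepsilon_i$ on $\PP$, and we extend it $\OO$-linearly.
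It commutes with derivatives because $\varepsilon_i(K)$ solves the KZ equation.
The properties 1) and 3) are clear. The property 2) holds by construction at four vertices, and at $S_3\cap S_5$ it is the pentagon equation
$\Phi^{\mathfrak m}_3\Phi^{\mathfrak m}_2\Phi^{\mathfrak m}_1=\Phi^{\mathfrak m}_5\Phi^{\mathfrak m}_4$.
\end{proof}

For a non-empty two-sided index $\bk$, let $U_\bk(s,t)\in\Q[[s,t]]$ be obtained by multiplying each term of \eqref{twosided} by
$s^{n_r}t^{N-n_r}$ and summing also over $N$. It converges for $|s|,|t|<1$, and \eqref{genfun} gives
\begin{equation}\label{diagonal}
U_\bk(s,s)=\frac s{1-s}\Li_{\D(\bk)}(s).
\end{equation}
Put
\[V_\varnothing=\frac{st}{(1-s)(1-t)},\qquad
V_\bk=\frac{t\bigl(U_\bk(s,t)-U_\bk(s,s)\bigr)}{t-s}-\delta\, U_\bk(s,t),\]
where $\delta=0$ or $1$ according as the last entry of $\bk$ is barred or not.
From $\sum_{j=0}^{m-1}s^{n+j}t^{m-j}=t(s^nt^m-s^{n+m})/(t-s)$ we get
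\begin{equation}\label{diffeq}
\begin{aligned}
s\partial_sU_{(\bk,1)}&=V_\bk,&\qquad s\partial_sU_{(\bk,j+1)}&=U_{(\bk,j)},\\
t\partial_tU_{(\bk,\bar1)}&=V_\bk,& t\partial_tU_{(\bk,\overline{j+1})}&=U_{(\bk,\bar j)}.
\end{aligned}
\end{equation}

\begin{lem}\label{pure}
The function $U_\bk$ belongs to $\PP+\frac1{1-t}\PP$ if the last entry of $\bk$ is unbarred, and to $\PP+\frac1{1-s}\PP$ if it is barred.
\end{lem}

\begin{proof}
We use induction on the weight. Suppose that $\bk'$ is empty or that the assertion holds for $\bk'$.
By \eqref{diagonal}, $V_{\bk'}/st$ is then a $\PP$-linear combination of
\[\frac1{s(t-s)},\quad\frac1{s(1-s)(t-s)},\quad\frac1{s(1-t)(t-s)},\quad\frac1{st},\quad\frac1{st(1-t)},\quad\frac1{(1-s)(1-t)}.\]
Multiplied by $ds\wedge dt$, each of these lies in $\Omega^1\wedge\Omega^1$. This space is spanned by the forms
$ds\wedge dt/\bigl((s-\alpha)(t-\beta)\bigr)$ with $\alpha\in\{0,1,t\}$, $\beta\in\{0,1\}$,
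and also by those with $\alpha\in\{0,1\}$, $\beta\in\{0,1,s\}$.

Let the last entry of $\bk$ be unbarred. By \eqref{diffeq} and the induction hypothesis,
\[\partial_sU_\bk\in\sum_{\alpha\in\{0,1,t\}}\frac1{s-\alpha}\Bigl(\PP+\frac1{1-t}\PP\Bigr).\]
Hence (b) gives $U_\bk=h+g(t)$ with $h\in\PP+\frac1{1-t}\PP$ and a function $g$ of $t$ alone.
Near $S_5$, an element of $\PP$ is, up to $o(1)$, a polynomial in $\log q$ with coefficients in $\R\otimes\PP_1(s)$.
Letting $t\to s$ and using \eqref{diagonal}, we see that $g$ lies in the real span of $\PP_1(t)+\frac1{1-t}\PP_1(t)$.
The expansion of $g=U_\bk-h$ at the base point has rational coefficients.
Applying a $\Q$-linear retraction $\R\to\Q$ to the coefficients, we conclude that $g\in\PP_1(t)+\frac1{1-t}\PP_1(t)$.
The barred case is the same with $s$ and $t$ interchanged.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{regthm}]
We first show that, for any two-sided index $\bk$ having a bar, $\varepsilon_2(U_\bk)$ contains no negative power of $q$.
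If the last entry is barred, this follows from Lemmas~\ref{pure} and~\ref{sides}.
Otherwise $\bk=(\bk',j)$, where $\bk'$ has a bar. By induction on the length and \eqref{diagonal},
$\varepsilon_2(V_{\bk'})$ contains no negative power of $q$.
Expand at the vertex $S_1\cap S_2$ in $s$, $1-t$ and their logarithms.
Since $U_\bk$ is divisible by $s$, the properties 1) and 2) show that only positive powers of $s$ occur in its expansion.
On such series $s\partial_s$ is injective and preserves the exponent of $1-t$.
So $(s\partial_s)^jU_\bk=V_{\bk'}$ implies that no negative power of $1-t$ occurs, which is the claim.

Now let $\bk=(\bk',j)$ be admissible and have a bar, and put $F=(1-t)U_\bk$.
We have just seen that $\varepsilon_2(F)$ contains only positive powers of $(1-t)/(1-s)$.
By Lemma~\ref{pure}, both $F$ and $s\partial_sF=(1-t)U_{(\bk',j-1)}$ lie in $\PP+(1-t)\PP$; here we use $j\ge2$.
Hence their images under $\varepsilon_3$ contain no negative power of $q$.
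In the coordinates of $S_3$ we have $s=1-q$ and $\partial_s=q^{-1}(p\partial_p-q\partial_q)$.
Therefore the part $F_0\in\VV[\log q]$ of order $q^0$ in $\varepsilon_3(F)$ satisfies
\[(p\partial_p-q\partial_q)F_0=0.\]
By the property 2) at $S_2\cap S_3$, the expansion of $F_0$ at $p=0$ contains only positive powers of $p$.
On $p^i\HH[\log p,\log q]$ the operator $p\partial_p-q\partial_q$ is $i$ plus a locally nilpotent operator, so $F_0=0$.
Thus only positive powers of $1-s$ occur in the expansion of $F$ at $S_3\cap S_5$.

Finally we reach the same vertex along $S_4S_5$. Since $F$ is a power series in $s$ and $t$, the coefficients of $\varepsilon_4(F)$ are
polynomials in $p$, and its expansion at $S_4\cap S_5$ is simply this power series.
By the property 2) and \eqref{diagonal}, the part of order $q^0$ in $\varepsilon_5(F)$ is $F(s,s)=s\Li_{\D(\bk)}(s)$.
Its constant term at $s=1$ is $\zm(\reg\D(\bk))$, and this vanishes by the preceding paragraph.
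\end{proof}

\section{The drop 1 relation and a basis of all relations}\label{sec:basis}

For a two-sided index $\bk$, let $\bk^\diamond$ be the formal sum obtained by replacing each entry $1$ by $1+\bar1$.
When $\bk$ is an admissible index, $\zeta_N(\bk^\diamond)$ is the multiple zeta-diamond value of \cite{HMSW}.
An index with all entries in $\{2,3\}$ is called a \emph{Hoffman index}.
If an index $\bl=(l_1,\ldots,l_r)$ contains no 1, its dual is
\[\bl^\dagger=(\underbrace{1,\ldots,1}_{l_r-2},2,\ \ldots,\ \underbrace{1,\ldots,1}_{l_1-2},2).\]
If moreover $\bl$ is not a Hoffman index, then $\bl^\dagger$ contains two adjacent 1's, and we let $\bl^\flat$ be the result of replacing
the first such pair by $\bar2$. For every admissible index $\bk$ which is not a Hoffman index, we define
\begin{equation}\label{defR}
R(\bk)\coloneqq\begin{cases}
\bk-\D(\bk^\diamond)&\text{if $\bk$ contains 1},\\[2pt]
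\reg\D\bigl((\bk^\flat)^\diamond\bigr)&\text{if $\bk$ contains no 1}.
\end{cases}
\end{equation}
These are the relations (I) and (II) of the introduction. For example,
\begin{gather*}
R(1,1,2)=(1,1,2)-(4),\quad R(1,3)=(1,3)-(4)+(2,2),\quad R(4)=(4)-4(1,3),\\
R(5)=(5)+8(1,4)+4(2,3)+2(3,2)-24(1,1,3)-8(1,2,2).
\end{gather*}

\begin{thm}\label{main}
Let $k\ge2$. The elements $R(\bk)$, where $\bk$ runs over the admissible indices of weight $k$ which are not Hoffman indices,
lie in $\RR_k^0$ and form a $\Z_{(2)}$-basis of the kernel of
\[\zm\colon\Z_{(2)}\otimes\RR^0_k\longrightarrow\HH.\]
In particular, they form a basis of the space of all $\Q$-linear relations among motivic multiple zeta values of weight $k$.
\end{thm}

If the stuffle product $*$ is allowed, the entry $\bar2$ is needed only in the first position.

\begin{cor}\label{ideal}
The $*$-ideal of all relations among motivic multiple zeta values is generated by the drop~1 relations $\bk-\D(\bk^\diamond)$
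for admissible indices $\bk$, together with the elements $\reg\D(\bar2,\bk^\diamond)$ for admissible indices $\bk$ with entries in $\{1,2\}$.
\end{cor}

The theorem rests on the two computations in the next proposition. The first is the theorem of \cite{HMSW}.
We include a proof because Lemma~\ref{special} makes it short.

\begin{prop}\label{key}
1) For an admissible index $\bk$, no index occurring in $\D(\bk^\diamond)$ contains $1$.

2) Let $\bk=(\bk_r,2,\ldots,\bk_1,2)$, where each $\bk_i$ is a possibly empty sequence of $1$'s and $\bar2$'s. Then
\[\D(\bk^\diamond)\equiv\bigl(\wt(\bk_1)+2,\ldots,\wt(\bk_r)+2\bigr)\pmod{2\RR}.\]
\end{prop}

\begin{proof}
1) Let $\WW'$ be the ring of series over $\Z$ in letters $z_j$ of weight $j\ge1$, and put $y=z_1$.
Define $\pi$ by $a_j\mapsto z_j$, $b_1\mapsto y$ and $b_j\mapsto0$ $(j\ge2)$.
The coefficient of $z_{k_1}\cdots z_{k_r}$ on the left of the formula in Lemma~\ref{special} is $\D(\bk^\diamond)$.
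It is therefore enough to show that $\rho'_\bl(1)\in\WW'y$ whenever $\bl$ contains $1$.

We have $B(v)=v(v-y)^{-1}$. Put
\[C=1+\sum_{j\ge1}z_j(M-y)^{-j},\qquad y'=CyC^{-1},\qquad E_i=\sum_{j\ge1}z_{i+j-1}(M-y)^{-j},\]
and $E=\sum_{i\ge1}E_iu^{-i}$. Since $(M-y)-u=v-y$, we have $A(u)=C+E(v-y)$, and hence
\[(v-y')A(u)(v-y)^{-1}=C+(v-y')E=A(u)+Ey-y'E.\]
Define $\sigma'_M(z_i)=z_i+E_iy-y'E_i$. From $E_1=C-1$ we get $\sigma'_M(y)=y'$, so the last identity is exactly \eqref{exchange}.

Modulo $M^{-2}$ we have $\sigma'_M(X)\equiv X+M^{-1}(Xy-yX)$, and thus
\[\rho'_1(X)=yX+(Xy-yX)+Xy=2Xy\in\WW'y.\]
Moreover, every word in $A(M)-C$ ends in $y$. The same is then true of
\[\sigma'_M(y)A(M)=Cy+y'\bigl(A(M)-C\bigr).\]
Hence all $\rho'_j$ preserve $\WW'y$, and the assertion follows.

2) Let $\WW'$ be the ring of series over $\F_2$ in letters $y,z,e$ of weights $1,2,2$.
Let $\pi$ send $a_1$ and $b_1$ to $y$, $a_2$ to $z$, $b_2$ to $e$, and the other letters to $0$. Then
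\[A(u)=u^{-2}P(u),\qquad B(v)=v^2Q(v)^{-1},\]
where $P(u)=u^2+yu+z$ and $Q(v)=v^2+yv+e$. In characteristic 2, the sum
\begin{equation}\label{kappa}
\kappa\coloneqq P(u)+Q(v)=M^2+yM+z+e
\end{equation}
depends only on $M=u+v$. We have
\[P(u)Q(v)^{-1}=1+\kappa Q(v)^{-1}=\kappa\bigl(1+Q(v)^{-1}\kappa\bigr)\kappa^{-1}=\kappa\,Q(v)^{-1}P(u)\,\kappa^{-1}.\]
So $\sigma'_M(X)=\kappa X\kappa^{-1}$ satisfies the hypotheses of Lemma~\ref{special}. Since $\kappa=Q(M)+z=P(M)+e$, we obtain
\[B(M)\,\sigma'_M(X)\,A(M)=\bigl(1+Q(M)^{-1}z\bigr)\,X\,\bigl(1+\kappa^{-1}e\bigr).\]
This operator preserves the left ideal $\WW'e$. Modulo $\WW'e$ it is the left multiplication by
\[1+Q(M)^{-1}z=1+\sum_{j\ge2}M^{-j}c_{j-2}\,z,\]
where $c_m$ is the sum of all words of weight $m$ in $y$ and $e$. With $c_{-1}=0$, it follows that
\[\rho'_\bl(1)\equiv c_{l_n-2}\,z\cdots c_{l_1-2}\,z\pmod{\WW'e}\qquad\text{for }\bl=(l_1,\ldots,l_n).\]
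Let $w$ be the word obtained from $\bk$ by $1\mapsto y$, $2\mapsto z$, $\bar2\mapsto e$. It ends in $z$.
Hence it occurs in $\rho'_\bl(1)$ if and only if $\bl=(\wt(\bk_1)+2,\ldots,\wt(\bk_r)+2)$.
Comparing the coefficients of $w$ in Lemma~\ref{special} gives the congruence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $\bk$ contains 1. By Proposition~\ref{key} 1), $R(\bk)$ lies in $\RR^0_k$ and is equal to $\bk$ minus a combination of indices without 1.
Since $\D(\bk)=\bk$, we have $R(\bk)=-\reg\D(\bk^\diamond-\bk)$, and each term of $\bk^\diamond-\bk$ is admissible and has a bar.
Suppose next that $\bk$ contains no 1. Then each term of $(\bk^\flat)^\diamond$ is admissible and has a bar.
Proposition~\ref{key} 2) and the integrality of $\reg$ give
\begin{equation}\label{congruence}
R(\bk)\equiv\bk\pmod{2\RR^0_k}.
\end{equation}
In both cases $\zm(R(\bk))=0$ by Theorem~\ref{regthm}.

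Arrange the admissible indices of weight $k$ in three groups: those containing 1, the other non-Hoffman indices, and the Hoffman indices.
The matrix which expresses the $R(\bk)$ and the Hoffman indices in terms of all admissible indices is then unitriangular modulo 2.
Its determinant is odd, so these elements form a basis of $\Z_{(2)}\otimes\RR^0_k$.
By Brown's theorem \cite[Theorem~1.1]{Br2}, the values $\zm(\bh)$ for Hoffman indices $\bh$ are linearly independent over $\Q$.
Hence the $R(\bk)$ form a basis of the kernel.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{ideal}]
A non-Hoffman index without 1 is uniquely of the form $(\bl,\bh)$, where the last entry of $\bl$ is at least 4 and $\bh$ is a possibly
empty Hoffman index. The indices $\bl^\flat$ for such $\bl$ are precisely the $(\bar2,\bk)$ in the statement.
Since $\zm$ obeys the stuffle product rule \cite{So}, $R(\bl)*\bh$ is a relation, and it is congruent to $\bl*\bh$ modulo 2 by \eqref{congruence}.
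The product $\bl*\bh$ is the sum of $(\bl,\bh)$ and of indices without 1 in which the last entry $\ge4$ is followed by fewer entries.
Thus the matrix in the preceding proof remains invertible modulo 2 when each $R(\bl,\bh)$ is replaced by $R(\bl)*\bh$.
\end{proof}

\section{Various remarks}\label{sec:remarks}

\noindent{\bf 1.}
Let $d_k$ be the number of Hoffman indices of weight $k$, and $F_k$ the Fibonacci numbers with $F_1=F_2=1$.
The families (I) and (II) have $2^{k-2}-F_{k-1}$ and $F_{k-1}-d_k$ members respectively.
By Theorem~\ref{main}, Zagier's dimension conjecture in weight $k$ holds if and only if they form a basis of the relations among the real numbers $\zeta(\bk)$.

For these real numbers, Theorem~\ref{regthm} may be replaced by the estimate \eqref{estimate}.
Then Propositions~\ref{expand} and~\ref{key} show that the $\zeta(\bh)$ for Hoffman indices $\bh$ span all multiple zeta values over $\Z_{(2)}$.
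This statement is due to Brown \cite{Br2} over $\Q$ and to Hirose \cite{Hi} over $\Z_{(2)}$.
The argument here needs only finite sums, partial fractions and the regularization at $s=1$.

\bigskip
\noindent{\bf 2.}
By \eqref{congruence}, if $\bl$ contains no 1 and has an entry $\ge4$, then $\zm(\bl)$ is twice an integral combination of motivic multiple zeta values.
A related statement for the Grothendieck--Teichm\"uller Lie algebra over $\F_2$ is in \cite[\S2.2]{W}.
Now consider the interpolated values of \cite{Y},
\[\zeta^{\mathfrak m,\tau}(\bh)=\sum_\bl\tau^{\dep(\bh)-\dep(\bl)}\zm(\bl),\]
where $\dep$ is the number of entries and $\bl$ runs over the indices obtained from $\bh$ by changing some commas into plus signs.
If $\bh$ is a Hoffman index, every $\bl\ne\bh$ in the sum is of the above kind.
Hence, for every $\tau\in\Z_{(2)}$, the values $\zeta^{\mathfrak m,\tau}(\bh)$ for Hoffman indices $\bh$ form a basis of the $\Z_{(2)}$-module
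spanned by the motivic multiple zeta values. The case $\tau=1$ is an integral form of the zeta-star basis proposed in \cite{IKOO} and studied in \cite{Gl}.

\bigskip
\noindent{\bf 3.}
Other choices of $\pi$ in Lemma~\ref{special} give closed formulas over $\Z$. Take letters $y,z$ of weights $1,2$, and
\[A(u)=u^2P(u)^{-1},\qquad B(v)=1+y/v,\qquad P(u)=u^2-yu-z.\]
With $\kappa=M^2+yM-z$ we have $P(u)=\kappa-(M+u)(v+y)$, and therefore $(v+y)\kappa^{-1}P(u)=P(u)\kappa^{-1}(v+y)$.
This means that $\sigma'_M(X)=\kappa^{-1}X\kappa$ satisfies \eqref{exchange}, and we find
\[B(M)\,\sigma'_M(X)\,A(M)=(1+z\kappa^{-1})\,X\,\bigl(1+2My\,P(M)^{-1}\bigr).\]
The left factor can be ignored modulo the right ideal $z\WW'$.
Comparing the coefficients of $yz^{m_1}\cdots yz^{m_r}$ with $m_r\ge1$ and applying Theorem~\ref{regthm}, we obtain
\[\zeta^{\mathfrak m,1}(1,\underbrace{2,\ldots,2}_{m_1},\ \ldots,\ 1,\underbrace{2,\ldots,2}_{m_r})=\sum_\bl2^{\dep(\bl)}\zm(\bl),\]
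where $\bl$ is obtained from $(2m_1+1,\ldots,2m_r+1)$ by changing some commas into plus signs.
This is the motivic form of the two-one formula, which was conjectured by Ohno and Zudilin \cite{OZ} and proved by Zhao \cite{Z}.

\bigskip
\noindent{\bf 4.}
Kawashima's relation follows from the regularized double shuffle relation and the duality \cite[Theorem~6.7]{KY}, so it holds in $\HH$.
By Theorem~\ref{main}, each of the two conjectures mentioned in the introduction is, at the motivic level, equivalent to the statement that
the family in question implies the relations \eqref{defR}. We have not been able to prove this for either family.

The drop~1 relations contain the linear part of Kawashima's relation and its stuffle products with indices without 1,
and it is conjectured that they contain nothing more (see \cite{HMSW,Ba}).
If so, Corollary~\ref{ideal} shows that the $*$-ideal of all motivic relations is generated by the linear part of Kawashima's relation
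and the single family $\reg\D(\bar2,\bk^\diamond)$. The latter cannot be omitted, as $\zeta(4)=4\zeta(1,3)$ already shows.

\begin{thebibliography}{HMSW}

\bibitem[Ba]{Ba} H.~Bachmann, \emph{Multiple zeta values}, arXiv:2608.02230.

\bibitem[Bo]{Bo} A.~Borodin, \emph{Isomonodromy transformations of linear systems of difference equations}, Ann. of Math. \textbf{160} (2004), 1141--1182.

\bibitem[Br1]{Br1} F.~Brown, \emph{Multiple zeta values and periods of moduli spaces $\overline{\mathfrak M}_{0,n}$}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009), 371--489.

\bibitem[Br2]{Br2} F.~Brown, \emph{Mixed Tate motives over $\Z$}, Ann. of Math. \textbf{175} (2012), 949--976.

\bibitem[DG]{DG} P.~Deligne and A.~B.~Goncharov, \emph{Groupes fondamentaux motiviques de Tate mixte}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{38} (2005), 1--56.

\bibitem[Dr]{Dr} V.~G.~Drinfeld, \emph{On quasitriangular quasi-Hopf algebras and on a group that is closely connected with $\mathrm{Gal}(\overline\Q/\Q)$}, Leningrad Math. J. \textbf{2} (1991), 829--860.

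\bibitem[ES]{ES} B.~Enriquez and L.~Schneps, \emph{A simplified version of OpenAI's proof of the Deligne--Drinfeld conjecture}, arXiv:2612.14051.

\bibitem[Gl]{Gl} C.~Glanois, \emph{Unramified Euler sums and Hoffman $\star$ basis}, arXiv:1603.05178.

\bibitem[Hi]{Hi} M.~Hirose, \emph{Confluence relations, Hoffman basis over $\Z_{(2)}$, and the Deligne--Drinfeld conjecture}, arXiv:2610.23719.

\bibitem[HMSW]{HMSW} M.~Hirose, T.~Maesaka, S.~Seki and T.~Watanabe, \emph{The $\Z$-module of multiple zeta values is generated by ones for indices without ones}, arXiv:2505.07221.

\bibitem[HS]{HS} M.~Hirose and N.~Sato, \emph{Iterated integrals on $\mathbb P^1\setminus\{0,1,\infty,z\}$ and a class of relations among multiple zeta values}, Adv. Math. \textbf{348} (2019), 163--182.

\bibitem[IKOO]{IKOO} K.~Ihara, J.~Kajikawa, Y.~Ohno and J.~Okuda, \emph{Multiple zeta values vs. multiple zeta-star values}, J. Algebra \textbf{332} (2011), 187--208.

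\bibitem[IKZ]{IKZ} K.~Ihara, M.~Kaneko and D.~Zagier, \emph{Derivation and double shuffle relations for multiple zeta values}, Compos. Math. \textbf{142} (2006), 307--338.

\bibitem[KXY]{KXY} M.~Kaneko, C.~Xu and S.~Yamamoto, \emph{A generalized regularization theorem and Kawashima's relation for multiple zeta values}, arXiv:2011.14338.

\bibitem[KY]{KY} M.~Kaneko and S.~Yamamoto, \emph{A new integral-series identity of multiple zeta values and regularizations}, Selecta Math. \textbf{24} (2018), 2499--2521.

\bibitem[Kaw]{Kaw} G.~Kawashima, \emph{A class of relations among multiple zeta values}, J. Number Theory \textbf{129} (2009), 755--788.

\bibitem[MSW]{MSW} T.~Maesaka, S.~Seki and T.~Watanabe, \emph{Deriving two dualities simultaneously from a family of identities for multiple harmonic sums}, arXiv:2402.05730.

\bibitem[OZ]{OZ} Y.~Ohno and W.~Zudilin, \emph{Zeta stars}, Commun. Number Theory Phys. \textbf{2} (2008), 325--347.

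\bibitem[OAI]{OAI} OpenAI, \emph{The Deligne--Drinfeld conjecture}, preprint (2026), github.com/openai/math.

\bibitem[So]{So} I.~Soud\`eres, \emph{Motivic double shuffle}, Int. J. Number Theory \textbf{6} (2010), 339--370.

\bibitem[W]{W} T.~Willwacher, \emph{The Deligne--Drinfeld conjecture after OpenAI}, arXiv:2610.15592.

\bibitem[Y]{Y} S.~Yamamoto, \emph{Interpolation of multiple zeta and zeta-star values}, J. Algebra \textbf{385} (2013), 102--114.

\bibitem[Z]{Z} J.~Zhao, \emph{Identity families of multiple harmonic sums and multiple zeta star values}, J. Math. Soc. Japan \textbf{68} (2016), 1669--1694.

\end{thebibliography}

\end{document}
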